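\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\newcommand{\too}{\longrightarrow}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}
\newcommand{\qin}{\quad\in\quad}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
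\newcommand{\Zm}[1]{\mathcal{Z}^{[#1]}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kn}{\mathrm{K}(n)}
\newcommand{\Tn}{\mathrm{T}(n)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm{L}}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\BAut}{BAut}
\DeclareMathOperator{\CMon}{CMon}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Gp}{Gp}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cofib}{cofib}
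\DeclareMathOperator*{\colim}{colim}

\title{The reach of Tate vanishing in higher semiadditivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\infty$-semiadditivity of $\Kn$-local and $\Tn$-local spectra can be deduced from Tate vanishing.
We show that this implication holds in every compactly generated $p$-local stable category, and that it already fails for dualizable categories.
For every $m\geq1$ we construct a dualizable stable category which is $m$-semiadditive but not $(m{+}1)$-semiadditive.
We also construct non-zero objects of infinite semiadditive height.
This disproves the bootstrap and height finiteness conjectures of Carmeli--Schlank--Yanovski.
The main tool is a form of the Segal conjecture for $\pi$-finite $p$-spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Background}

A category\footnote{All categories are $\infty$-categories, and a prime $p$ is fixed throughout.} is $m$-semiadditive if the inductively defined norm maps
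\[
	\Nm\colon \colim_A X \too \lim_A X
\]
are isomorphisms for all $m$-truncated $\pi$-finite spaces $A$.
For stable categories, the case $m=1$ is the vanishing of the Tate constructions of finite groups.
It holds in $\Sp_{\Kn}$ by Greenlees--Hovey--Sadofsky \cite{GS,HSa} and in $\Sp_{\Tn}$ by Kuhn \cite{Kuhn}.
Hopkins--Lurie \cite{HL} proved that $\Sp_{\Kn}$ is $\infty$-semiadditive, and Carmeli--Schlank--Yanovski \cite{TeleAmbi} did the same for $\Sp_{\Tn}$.
Ben-Moshe \cite{BM} later obtained the $\Kn$-local theorem from redshift in algebraic K-theory.

The last two proofs start from Tate vanishing.
The \emph{bootstrap conjecture} \cite[Conjecture 1.1.5]{TeleAmbi} predicts that nothing more is ever needed: every $1$-semiadditive $p$-local stable presentable category should be $\infty$-semiadditive.
This is known for localizations of spectra at homotopy rings \cite[Theorem B]{TeleAmbi}.
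The most general result that we know of is the bounded bootstrap theorem \cite[Theorem E]{AmbiHeight}, which assumes that the category is generated by objects annihilated by non-zero finite spectra.

The paper \cite{AmbiHeight} also defines a notion of height in terms of the cardinalities $|\BB^nC_p|$.
The \emph{height finiteness conjecture} \cite[\S4.2]{AmbiHeight} predicts that a stable $\infty$-semiadditive category has no non-zero objects of infinite height.
A third expectation was that stable presentable categories of height $n$ are $\Tn$-local.
Yuan \cite{Yuan} disproved this for $n=1$, using the Segal conjecture to make the $p$-complete sphere $\Sph_p$ a higher commutative monoid of height $1$.
Subramanian \cite{Sub} has recently given further examples of height $1$.

\subsection*{Overview}

We first show that all three expectations are correct for compactly generated categories, with no chromatic hypothesis.

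\begin{theorem}[Theorem \ref{cg}]\label{A}
Let $\CC$ be a $p$-local stable presentable category with a set of compact generators $X$ such that $X^{tC_p}=0$ for the trivial action.
Then $\CC$ is $\infty$-semiadditive, and $\CC\simeq\prod_{0\leq n<\infty}\CC_n$ where $\CC_n$ has $\Tn$-local mapping spectra.
\end{theorem}

This contains the theorems on $\Sp_{\Kn}$ and $\Sp_{\Tn}$.
It does not reprove them, since we obtain it by a short reduction to the bounded bootstrap theorem.

Our main results say that compact generation is essential.
Recall that a stable presentable category is \emph{dualizable} if it is a retract in $\PrL$ of a compactly generated one.
Let $\Zm{m}$ be the universal $m$-semiadditive $p$-local stable presentable category, which consists of the $m$-commutative monoids in $p$-local spectra.

\begin{theorem}[Theorems \ref{universal-fails} and \ref{dbl-fails}]\label{B}
For every $1\leq m<\infty$, the category $\Zm{m}$ is not $(m{+}1)$-semiadditive.
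Moreover, there is a dualizable $p$-local stable category which is $m$-semiadditive and not $(m{+}1)$-semiadditive.
\end{theorem}

Thus the bootstrap conjecture is false, and it stays false if $1$ is replaced by any larger integer.
The other two expectations fail as well.
For a space $X$, write $\Sph[X]:=\Sigma^\infty_+X$ and let $\Sph_p[X]$ be its $p$-completion.
For $1\leq n\leq\infty$ set
\[
	R_n:=\prod_K\Sph_p[\BAut(K)],
\]
where $K$ runs over the connected $(n{-}1)$-truncated $\pi$-finite $p$-spaces up to equivalence.
For example, $R_1=\Sph_p$.

\begin{theorem}[Theorems \ref{heights} and \ref{dbl-heights}]\label{C}
For every $1\leq n\leq\infty$, the non-zero connective spectrum $R_n$ underlies an object of $\Zm{\infty}$ of height $n$.
Moreover, there is a non-zero dualizable $\infty$-semiadditive $p$-local stable category all of whose objects have height $n$, and which for $n<\infty$ is not $\Tn$-local.
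\end{theorem}

The case $n=\infty$ disproves the height finiteness conjecture.
The finite cases extend Yuan's example to every positive height.

The idea is easiest to see in Theorem \ref{B} for $m=1$.
For a finite $p$-group $G$, the Segal conjecture identifies $\Sph_p^{\BB G}$ with the $p$-completed group completion of the finite coverings of $\BB G$.
To integrate a connected covering $E\to\BB G$ along $\BB G\to\BB G'$, Yuan replaces the fibers of $E\to\BB G'$ by their sets of components.
There is a second possibility: keep $E\to\BB G'$ if it is a covering, and discard it otherwise.
This gives a $1$-commutative monoid structure on $\Sph_p$ with $|\BB C_p|=0$.
On the other hand, $\Sph_p^{\BB^2C_p}\simeq\Sph_p$ by a theorem of Lee (see \cite[\S1.1]{Yuan}).
These two facts prevent the norm map of $\BB^2C_p$ from being invertible.

In general we replace coverings by local systems of $\pi$-finite $p$-spaces.
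There are then infinitely many types of fibers, and we complete with respect to the type.
The contribution of each type is controlled by the following result.

\begin{theorem}[Theorem \ref{segal}]\label{D}
Let $A$ and $X$ be $\pi$-finite $p$-spaces, with $A$ connected. Then
\[
	\bigoplus_{(H)}\Sph_p[\Map(A_H,X)_{hW(H)}]\iso\Sph_p[X]^A.
\]
Here $H$ runs over the subgroups of $\pi_1A$ up to conjugacy, $A_H\to A$ is the associated covering, and $W(H)$ is the Weyl group.
\end{theorem}

For $1$-truncated $A$ and $X$ this is Carlsson's theorem \cite{Car} in the form of Lewis--May--McClure \cite{LMM}.
For $X=\pt$ and simply connected $A$ it is Lee's theorem.
When $A$ classifies an elementary abelian group it is close to the work of Lannes and Zarati \cite{LZ}, and we claim no novelty for that case.
Different extensions of the Segal conjecture to infinite complexes appear in \cite{BS,Sub}.
Our proof uses the Segal conjecture for the Tate diagonal \cite{LNR,NS} and the Eilenberg--Moore theorem.

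The dualizable examples are then produced from the universal ones by a general construction with almost modules (Proposition \ref{hull}).

One natural case of the bootstrap conjecture is not decided here.

\begin{question}
Is every $1$-semiadditive Bousfield localization of $\Sp_{(p)}$ also $\infty$-semiadditive?
\end{question}

\section{Higher commutative monoids}

This section fixes notation and collects the facts on higher semiadditivity that we use.

We abbreviate ``$\pi$-finite $p$-space'' to \emph{$p$-finite space}; the set of components may have any finite size.
For $0\leq m\leq\infty$, let $\PP_m$ be the category of $m$-truncated $p$-finite spaces, and put $\PP:=\PP_\infty$.
By the long exact sequence of homotopy groups, $\PP$ is closed under finite limits and under colimits indexed by $p$-finite spaces.
It is also closed under limits indexed by a $p$-finite space $A$.
Indeed, $A$ has a CW structure with finite skeleta, and a limit of uniformly truncated spaces can be computed on a skeleton.
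The same holds for $\pi$-finite spaces.

We write $Y[A]$ and $Y^A$ for the constant colimit and limit.
In an $m$-semiadditive category, the \emph{cardinality} of $A\in\PP_m$ is the natural endomorphism
\[
	|A|\colon Y\too Y^A\xrightarrow{\Nm^{-1}}Y[A]\too Y.
\]
Colimit preserving functors between $m$-semiadditive categories preserve cardinalities \cite[\S3.2]{TeleAmbi}.

\begin{defn}
For $1\leq m\leq\infty$, let $\Zm{m}\subset\Fun(\Span(\PP_m),\Sp_{(p)})$ be the full subcategory of functors $M$ satisfying the \emph{Segal condition}: for every $A\in\PP_m$, restriction to the points of $A$ gives an isomorphism $M(A)\to M(\pt)^A$.
\end{defn}

The functor $M\mapsto M(\pt)$ on $\Zm{m}$ is conservative and preserves limits.
The next result is due to Harpaz \cite[\S5]{Harpaz}.
See \cite[\S4]{BMS} and \cite[\S2]{Yuan} for the $p$-typical version, and \cite[Corollary 4.4.23]{HL} for the fact that $p$-typical $m$-semiadditivity suffices in $p$-local categories.

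\begin{prop}\label{mode}
The category $\Zm{m}$ is a symmetric monoidal localization of $\Fun(\Span(\PP_m),\Sp_{(p)})$ with the Day convolution.
It is stable, presentable and $m$-semiadditive, and so is every module over it in $\PrL$.
For $A\in\PP_m$, the cardinality $|A|$ acts on $M(\pt)$ through the span $\pt\leftarrow A\to\pt$.
\end{prop}

\begin{defn}[{\cite[\S3.1]{AmbiHeight}}]
An object $Y$ has \emph{height $\leq n$} if $|\BB^nC_p|$ is invertible on $Y$.
It has \emph{height $>n$} if $\Map(Y',Y)\simeq\pt$ for all $Y'$ of height $\leq n$.
It has \emph{height $n$} if it has height $\leq n$ and $>n-1$, and \emph{height $\infty$} if it has height $>n$ for all $n$.
\end{defn}

If the limit of the tower $\cdots\to Y\to Y$ along $|\BB^nC_p|$ vanishes, then $Y$ has height $>n$.
Indeed, for $Y'$ of height $\leq n$, naturality shows that $\Map(Y',-)$ carries this tower to a tower of isomorphisms.

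We shall detect the failure of semiadditivity with the following formula.

\begin{lem}\label{entry}
Let $Y$ be an object of an $m$-semiadditive presentable category, and let $A=\BB^{m+1}C_p$. The composite
\[
	Y\too Y[A]\xrightarrow{\ \Nm\ }Y^A\too Y,
\]
whose outer maps are induced by the base point, is $|\BB^mC_p|$.
\end{lem}

\begin{proof}
By the inductive definition of the norm \cite[\S4]{HL}, its component at a pair of points $(a,b)$ is the integral of the transport maps over the space of paths from $a$ to $b$.
For a constant local system and $a=b$, this is $|\Omega A|$.
\end{proof}

\section{Compactly generated categories}

Here we prove Theorem \ref{A}. We need two results of Carmeli--Schlank--Yanovski.

\begin{prop}[{\cite[Theorems E and G]{AmbiHeight}}]\label{bounded}
Let $\CC$ be a $1$-semiadditive $p$-local stable presentable category.
\begin{enumerate}
\item Suppose that $\CC$ is generated by objects $X$ for which there is a non-zero finite $p$-local spectrum $F$ with $F\otimes X=0$.
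Then $\CC$ is $\infty$-semiadditive and $\CC\simeq\prod_{n<\infty}\CC_n$, where $\CC_n$ consists of the objects of height $n$.
\item If $\CC$ is a module over $L_N^f\Sp$, then it is a module over $\prod_{k\leq N}\Sp_{\mathrm{T}(k)}$.
\end{enumerate}
\end{prop}

The next lemma is a standard kind of application of the nilpotence theorem; compare \cite[\S5.4]{TeleAmbi}.

\begin{lem}\label{ring}
Let $R$ be a $p$-local ring spectrum with $R^{tC_p}=0$ for the trivial action.
Then $R\otimes F\otimes F^\vee=0$ for some non-zero finite $p$-local spectrum $F$.
\end{lem}

\begin{proof}
The composite $R[\BB C_p]\iso R^{\BB C_p}\to R$ is obtained by tensoring $R$ with the transfer $\Sph[\BB C_p]\to\Sph$, and its image on $\pi_0$ contains $1$.
By compactness, the same is true for the restriction $g\colon\Sph[W]\to\Sph$ of the transfer to some connected finite skeleton $W$.
Hence $R\otimes g$ has a section.

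Choose $N$ with $2p^N-2>\dim W$.
For $N\leq n\leq\infty$, where $\mathrm{K}(\infty)=\Fp$, the Atiyah--Hirzebruch spectral sequence shows that $\Kn^0(W)\to\Kn^0(\pt)=\Fp$ is injective.
Since $g$ restricts to $p$ on a point, $\Kn\otimes g$ is null.
Therefore $\Kn\otimes R=0$ for these $n$.
If $F$ has type $N$, then the ring spectrum $R\otimes F\otimes F^\vee$ is $\Kn$-acyclic for all $0\leq n\leq\infty$, so it vanishes by \cite[Theorem 3]{HS}.
\end{proof}

\begin{thm}\label{cg}
Let $\CC$ be a $p$-local stable presentable category with a set of compact generators $X$ such that $X^{tC_p}=0$ for the trivial action.
Then $\CC$ is $\infty$-semiadditive, $\CC\simeq\prod_{n<\infty}\CC_n$, and $\CC_n$ is a module over $\Sp_{\Tn}$.
\end{thm}

\begin{proof}
Let $X$ be one of the generators and let $R$ be its endomorphism ring spectrum.
The functor $\hom(X,-)\colon\CC\to\Sp$ preserves limits and colimits, and hence Tate constructions.
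In particular $R^{tC_p}=0$.
For any $Y\in\CC^{\BB C_p}$, the spectrum $\hom(X,Y^{tC_p})\simeq\hom(X,Y)^{tC_p}$ is a module over $R^{tC_p}$, so it vanishes.
Thus $Y^{tC_p}=0$, and $\CC$ is $1$-semiadditive by \cite[Corollary 4.4.23]{HL}.

With $F$ as in Lemma \ref{ring}, the endomorphism ring of $F\otimes X$ is zero, so $F\otimes X=0$.
Proposition \ref{bounded}(1) now gives the first two claims.

For $N\geq n$, let $\CC_n^N\subset\CC_n$ be the full subcategory of $L_N^f\Sph$-modules, which is closed under limits and colimits.
By Proposition \ref{bounded}(2) it is a product of modules over the categories $\Sp_{\mathrm{T}(k)}$.
The $k$-th factor has height $k$ by \cite[Theorems 4.4.5 and F]{AmbiHeight}, so it vanishes unless $k=n$.
Hence $\CC_n^N$ is an $\Sp_{\Tn}$-module, and in particular $\CC_n^N=\CC_n^n$.
The projection of each generator to $\CC_n$ is annihilated by a non-zero finite spectrum, so by the thick subcategory theorem it lies in some $\CC_n^N$.
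These projections generate $\CC_n$, whence $\CC_n=\CC_n^n$.
\end{proof}

\section{The Segal conjecture for \texorpdfstring{$p$}{p}-finite spaces}

The goal of this section is Theorem \ref{D}. We allow twisted coefficients, which makes an induction possible.

For a commutative monoid $L$ in spaces, let $\Gp(L)$ be the $p$-completion of the spectrum obtained by group completing $L$.
Let $\Free(X)=\coprod_d(X^d)_{h\Sigma_d}$ be the free commutative monoid on a space $X$, so that $\Gp(\Free(X))=\Sph_p[X]$.

Let $X$ be a local system of spaces on $A\in\PP$.
A point of $\lim_A\Free(X)$ is a finite covering $E\to A$ together with a section of $X$ over $E$.
Let $\Gamma_AX$ be the union of those components where $E$ is connected, and let $\Gamma^d_AX$ be its part of degree $d$.
Decomposing coverings into components gives
\[
	\lim_A\Free(X)\simeq\Free(\Gamma_AX).
\]
For connected $A$ we have $\Gamma_AX\simeq\coprod_{(H)}(\lim_{A_H}X)_{hW(H)}$, in the notation of Theorem \ref{D}.
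In particular, $\Gamma_AX$ is $p$-finite, respectively $\pi$-finite, if the values of $X$ are.
We study the limit comparison map
\[
	\sigma_{A,X}\colon\Sph_p[\Gamma_AX]\simeq\Gp\bigl(\lim_A\Free(X)\bigr)\too\lim_A\Sph_p[X].
\]

\begin{defn}
A $p$-finite space $A$ is \emph{good} if $\sigma_{A,X}$ is an isomorphism for every $X\colon A\to\PP$.
\end{defn}

\subsection*{Totalizations and transfers}

Our first tool is a convergence statement in the spirit of \cite{Bou87}.

\begin{lem}\label{tot}
Let $Y^\bullet$ be a cosimplicial object of $\PP_r$ with $r<\infty$. Then
\[
	\Sph_p[\Tot Y^\bullet]\iso\Tot\Sph_p[Y^\bullet].
\]
\end{lem}

\begin{proof}
A finite $p$-group acts nilpotently on any $\Fp$-vector space.
The Eilenberg--Moore theorem therefore shows that the cochain functor $C^*(-;\Fp)\colon\PP^\op\to\CAlg_{\Fp}$ preserves finite colimits; see \cite{Dwyer} and \cite[\S1.1]{DAG}.
Each partial totalization $\Tot_nY^\bullet$ is a finite limit.
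It agrees with $\Tot Y^\bullet$ for large $n$, because all terms are $r$-truncated.
Consequently
\[
	\colim_{\Delta^\op}C^*(Y^\bullet;\Fp)\simeq\colim_nC^*(\Tot_nY^\bullet;\Fp)\simeq C^*(\Tot Y^\bullet;\Fp)
	\qin\CAlg_{\Fp}.
\]
The first colimit is sifted, so it is also a colimit of $\Fp$-modules.
All the spaces have finite type, so by dualizing we see that $Y\mapsto\Fp[Y]$ preserves the given totalization.

For $j\geq0$ we have $\Fp^{\otimes j+1}\simeq\bigoplus_i\Sigma^{d_i}\Fp$ as spectra, with $d_i\geq0$ and finitely many summands in each degree.
By connectivity, $\Fp^{\otimes j+1}\otimes\Sph[Y]\simeq\prod_i\Sigma^{d_i}\Fp[Y]$ naturally in $Y$, so this functor preserves the totalization too.
Finally, $\Sph_p[Y]$ is the limit of the Adams resolution $\Fp^{\otimes\bullet+1}\otimes\Sph[Y]$ by \cite{Bou79}, and limits commute with limits.
\end{proof}

For a finite covering $q\colon Z'\to Z$, sending a point to the sum of its preimages defines a map $\Free(Z)\to\Free(Z')$.
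Its group completion is the transfer, which is natural in pullback squares of coverings.

\begin{lem}\label{transfer}
If all fibers of $q$ have cardinality prime to $p$, then the composite $\Sph_p[Z]\to\Sph_p[Z']\to\Sph_p[Z]$ of the transfer with $q$ is an isomorphism.
\end{lem}

\begin{proof}
On the mod $p$ homology of each component of $Z$ it is multiplication by the degree.
\end{proof}

\subsection*{Eilenberg--MacLane spaces}

\begin{lem}\label{extension}
Let $f\colon A\to A'$ be a map in $\PP$. If $A'$ and all fibers of $f$ are good, then so is $A$.
\end{lem}

\begin{proof}
Given $X\colon A\to\PP$, we have $f_*\Free(X)\simeq\Free(X')$, where $X'\colon A'\to\PP$ sends $a$ to $\Gamma_{f^{-1}(a)}X$.
The map $\sigma_{A,X}$ factors as
\[
	\Gp\bigl(\lim_{A'}\Free(X')\bigr)\too\lim_{A'}\Sph_p[X']\too\lim_{A'}f_*\Sph_p[X].
\]
The first map is $\sigma_{A',X'}$, and the second is the limit of the maps $\sigma_{f^{-1}(a),X}$.
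\end{proof}

\begin{prop}\label{BCp}
The space $\BB C_p$ is good.
\end{prop}

\begin{proof}
For any space $X$ with a $C_p$-action we have $\Gamma_{\BB C_p}X\simeq X_{hC_p}\sqcup X^{hC_p}$, naturally in $X$.
Thus $\sigma_{\BB C_p,X}$ is the $p$-completion of a natural map
\[
	(\nu,c)\colon\Sph[X_{hC_p}]\oplus\Sph[X^{hC_p}]\too\Sph[X]^{hC_p},
\]
where $c$ is the limit comparison map of $\Sph[-]$.

We first identify $\nu$.
For the free orbit $X=C_p$ there are no homotopy fixed points, and $\Free(X)$ is coinduced from $\Free(\pt)$.
Group completion preserves finite products, so $\nu$ is an isomorphism in this case, as is the norm map.
The functor $X\mapsto\Sph[X_{hC_p}]$ preserves colimits, so it is left Kan extended from the full subcategory on the free orbit.
It follows that $\nu$ and the norm differ by a natural automorphism of their source.
Hence $\sigma_{\BB C_p,X}$ is an isomorphism if and only if the map
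\[
	\Sph[X^{hC_p}]\too\Sph[X]^{tC_p}
\]
induced by $c$ is a $p$-adic equivalence.

Suppose that $X=\Map(C_p,Y)$ is coinduced.
The last map is then the Tate diagonal $\Sph[Y]\to(\Sph[Y]^{\otimes p})^{tC_p}$ by \cite[Lemma IV.3.1]{NS}.
The Tate diagonal of a bounded below spectrum is a $p$-completion by \cite[Theorem III.1.7]{NS}, which extends \cite{LNR} (see \cite{Nik} for a short proof).
This settles the coinduced case.

Now let $X$ be $p$-finite, and let $X\to X^\bullet$ be its cobar resolution for the monad given by restriction to the trivial group followed by coinduction.
Each $X^n$ is coinduced, and its underlying space is a finite power of $X$.
The resolution is split after forgetting the action, so $X\simeq\Tot X^\bullet$ and $\Sph_p[X]\simeq\Tot\Sph_p[X^\bullet]$.
The second isomorphism shows that the target of $\sigma_{\BB C_p,-}$ preserves this totalization.
The first gives
\[
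	X^{hC_p}\simeq\Tot\,(X^\bullet)^{hC_p}
	\qquad\text{and}\qquad
	X_{hC_p}\simeq\Tot\,(X^\bullet)_{hC_p}.
\]
For the orbits we use that the forgetful functor from spaces over $\BB C_p$ to spaces preserves weakly contractible limits.
Both cosimplicial spaces are $p$-finite and uniformly truncated.
By Lemma \ref{tot}, the source of $\sigma_{\BB C_p,-}$ also preserves the totalization.
Thus $\sigma_{\BB C_p,X}$ is a limit of isomorphisms.
\end{proof}

\begin{prop}\label{BkCp}
The space $\BB^kC_p$ is good for every $k\geq1$.
\end{prop}

\begin{proof}
We use induction on $k$, starting from Proposition \ref{BCp}.
Let $k\geq2$, put $A=\BB^kC_p$, and let $X\colon A\to\PP$.
Let $A_\bullet$ be the \v{C}ech nerve of $\pt\to A$, augmented by $A_{-1}=A$.
It is a colimit diagram.
For $n\geq0$, the space $A_n=(\BB^{k-1}C_p)^n$ is good by induction and Lemma \ref{extension}.
It therefore suffices to show that $\Gp(\lim_{A_\bullet}\Free(X))$ is a limit diagram.

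This can be checked on the underlying augmented semi-cosimplicial object, so from now on we use only the face maps.
All $A_n$ are connected, and every face map, including the augmentation, has the connected fiber $\BB^{k-1}C_p$.
So the face maps are surjective on $\pi_1$, and pulling back a covering along them preserves both its degree and its set of components.
Our diagram is therefore
\[
	\Sph_p[\Gamma_{A_\bullet}X]\simeq\prod_{d\geq1}\Sph_p[\Gamma^d_{A_\bullet}X],
\]
where only finitely many factors are non-zero in each cosimplicial degree.
For the same reason, the $d$-th factor is a direct summand of the diagram $\Sph_p[Z^\bullet]$, where
\[
	Z^n:=\lim_{A_n}\,(X^d)_{h\Sigma_d}
\]
classifies all coverings of degree $d$ with a section of $X$.
It remains to show that $\Sph_p[Z^\bullet]$ is a limit diagram.

Let $P\subset\Sigma_d$ be a Sylow $p$-subgroup, and put $\widetilde Z^n:=\lim_{A_n}(X^d)_{hP}$.
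These spaces form an augmented cosimplicial limit diagram of uniformly truncated $p$-finite spaces.
By Lemma \ref{tot}, $\Sph_p[\widetilde Z^\bullet]$ is a limit diagram.
The map $\widetilde Z^n\to Z^n$ is a finite covering, whose fiber over a point is the fixed set of the corresponding monodromy action of $\pi_1A_n$ on $\Sigma_d/P$.
Since $\pi_1A_n$ is a $p$-group, this set has cardinality prime to $p$.
Since the face maps are surjective on $\pi_1$, they induce pullback squares of these coverings.
The transfers thus assemble into a map of augmented semi-cosimplicial spectra.
By Lemma \ref{transfer} this exhibits $\Sph_p[Z^\bullet]$ as a retract of $\Sph_p[\widetilde Z^\bullet]$, so it is a limit diagram.
\end{proof}

\subsection*{The general case}

\begin{thm}\label{segal}
For every $A\in\PP$ and every $X\colon A\to\PP$, the map $\sigma_{A,X}$ is an isomorphism.
\end{thm}

\begin{proof}
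Finite sets are good because $\Gp$ preserves finite products.
Using Postnikov towers and composition series of $p$-groups, every $p$-finite space is built by finitely many fibrations from a finite set and the spaces $\BB^kC_p$.
Now apply Lemma \ref{extension} and Proposition \ref{BkCp}.
\end{proof}

The fundamental group of $\BAut(K)$ need not be a $p$-group, so we need a small extension.

\begin{cor}\label{segal-aut}
Let $X$ be a connected $\pi$-finite space such that $\pi_iX$ is a $p$-group for $i\geq2$. Then for every $A\in\PP$,
\[
	\sigma_{A,X}\colon\Gp\bigl(\Map(A,\Free(X))\bigr)\iso\Sph_p[X]^A.
\]
\end{cor}

\begin{proof}
We may assume that $A$ is connected.
Let $X'\to X$ be the covering associated with a Sylow $p$-subgroup of $\pi_1X$, so that $X'\in\PP$.
Let $\theta$ be the composite $\Free(X)\to\Free(X')\to\Free(X)$ of the transfer with the projection.
We claim that $\theta$ induces an automorphism of $\Gp(\Map(A,\Free(X)))$.
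Applied to $A$ and to $\pt$, the claim exhibits $\sigma_{A,X}$ as a retract of $\sigma_{A,X'}$, which is an isomorphism by Theorem \ref{segal}.

The map $\theta$ sends a connected covering $E\to A$ with a map $E\to X$ to $E\times_XX'$.
Each component of $E\times_XX'$ has degree over $A$ at least that of $E$, and those of equal degree correspond to the lifts of $E\to X$ to $X'$.
So $\theta$ acts on the finite sum $\bigoplus_d\Sph_p[\Gamma^d_AX]$ by a triangular matrix.
Its $d$-th diagonal entry is the transfer of the covering $\Gamma^d_AX'\to\Gamma^d_AX$ followed by the projection.
The fibers of this covering are fixed sets of the $p$-groups $\pi_1E$ acting on a set of cardinality prime to $p$.
The diagonal entries are thus invertible by Lemma \ref{transfer}.
\end{proof}

\section{Higher commutative monoids from local systems}

We now construct the objects behind Theorems \ref{B} and \ref{C}.
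The starting point is the construction of \cite[\S2]{Yuan}, with finite sets replaced by $p$-finite spaces.

\subsection*{Completing with respect to the type}

Fix $0\leq r\leq\infty$.
The category $\PP_r$ has colimits indexed by $p$-finite spaces, given by $r$-truncating the colimit in spaces.
By Barwick's unfurling construction \cite{Barwick} (see also \cite[\S2]{Yuan}), we get a functor
\[
	\LL\colon\Span(\PP)\too\CMon,\qquad\LL(A):=\Fun(A,\PP_r)^\simeq,
\]
to commutative monoids in spaces.
The addition is disjoint union, and a span $A\xleftarrow{f}C\xrightarrow{g}A'$ acts by $g_!f^*$.

\begin{defn}
Let $\TT_r$ be the set of equivalence classes of connected objects of $\PP_r$, which we call \emph{types}.
For $S\subset\TT_r$, let $\LL^S(A)\subset\LL(A)$ be the submonoid of local systems $Y$ such that every component of every value $Y_a$ has type in $S$.
We write $S^c:=\TT_r\smallsetminus S$.
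\end{defn}

Sorting components by their type gives decompositions, natural for pullbacks,
\begin{equation}\label{split}
	\LL(A)\simeq\LL^S(A)\times\LL^{S^c}(A),
	\qquad
	\LL^{\{K\}}(A)\simeq\Map(A,\Free(\BAut(K))).
\end{equation}
Let $S_j\subset\TT_r$ be the set of $j$-truncated types $K$ with $\prod_i|\pi_iK|\leq p^j$.
These sets exhaust $\TT_r$.
They are finite, since there are finitely many choices for the homotopy groups, the actions of $\pi_1$ and the $k$-invariants.

Pushforward changes types, but only in a controlled way.

\begin{lem}\label{proper}
Let $\varphi$ be a span in $\PP$ from $A$ to $A'$.
\begin{enumerate}
\item For every finite $S'\subset\TT_r$ there is a finite $S\subset\TT_r$ such that $\varphi$ carries $\LL^{S^c}(A)$ into $\LL^{S'^c}(A')$.
\item If $1\leq r<\infty$ and $\varphi$ is a span in $\PP_r$, then $\varphi$ carries $\LL^{\TT_{r-1}^c}(A)$ into $\LL^{\TT_{r-1}^c}(A')$.
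\end{enumerate}
\end{lem}

\begin{proof}
Pullback preserves every $\LL^S$, so consider the pushforward of a local system $Y$ along $g\colon C\to A'$.
A component of $(g_!Y)_a$ has the form $\tau_{\leq r}E$, where $E$ is a component of the total space of $Y$ over the fiber $C_a$.
Choose a point of $E$, lying over $c\in C_a$, and let $K$ be the component of $Y_c$ containing it.
For $i\geq1$ we have an exact sequence
\[
	\pi_{i+1}(C_a,c)\too\pi_iK\too\pi_iE.
\]
Up to equivalence there are finitely many fibers $C_a$, and $K$ is $r$-truncated.
So if $\tau_{\leq r}E\in S'$, then $K\in S_j$ for some $j$ depending only on $g$ and $S'$.
This proves (1), with $S=S_j$.
In case (2) we have $\pi_{r+1}(C_a,c)=0$, so $\pi_rK\neq0$ implies $\pi_rE\neq0$.
\end{proof}

For the rest of this subsection we fix $1\leq m\leq\infty$ and a subset $T\subset\TT_r$ with the following property.

\begin{assum}\label{ideal}
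The submonoids $\LL^{T^c}(A)$ are preserved by all spans in $\PP_m$.
\end{assum}

Let $\JJ$ be the following category.
Its objects are the pairs $(A,S)$ with $A\in\PP_m$ and $S\subset T$ finite.
The space of maps $(A,S)\to(A',S')$ is the union of those components of $\Map_{\Span(\PP_m)}(A,A')$ which carry $\LL^{S^c}(A)$ into $\LL^{S'^c}(A')$.
Formally, $\JJ$ is a subcategory of the product of $\Span(\PP_m)$ with a contractible groupoid.
Let $\rho\colon\JJ\to\Span(\PP_m)$ be the projection.

The inclusions $\LL^{S^c}(A)\subset\LL(A)$ are monomorphisms, so they define a subfunctor of $\LL\circ\rho$.
Taking the cofiber gives a functor $G\colon\JJ\to\Sp_{(p)}$,
\[
	G(A,S):=\cofib\bigl(\Gp(\LL^{S^c}(A))\to\Gp(\LL(A))\bigr)\simeq\Gp(\LL^S(A)).
\]

\begin{defn}\label{M}
Let $M\colon\Span(\PP_m)\to\Sp_{(p)}$ be the right Kan extension of $G$ along $\rho$.
\end{defn}

\begin{prop}\label{monoid}
The functor $M$ belongs to $\Zm{m}$, and
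\[
	M(\pt)\simeq\lim_SG(\pt,S)\simeq\prod_{K\in T}\Sph_p[\BAut(K)].
\]
\end{prop}

\begin{proof}
The spectrum $M(A)$ is the limit of $G$ over the category of pairs $(\varphi\colon A\to A',S')$.
The finite subsets of $T$, ordered by reverse inclusion, map to this category by $S\mapsto(\mathrm{id}_A,S)$.
We claim that this functor is initial.

Since $\rho$ is an inclusion of components on mapping spaces, the comma category over $(\varphi,S')$ is the poset of finite $S\subset T$ such that $\varphi$ carries $\LL^{S^c}(A)$ into $\LL^{S'^c}(A')$.
This poset is closed under enlarging $S$, so it is weakly contractible if it is non-empty.
Choose a finite $U\subset\TT_r$ as in Lemma \ref{proper}(1), and put $S=U\cap T$.
Every element of $\LL^{S^c}(A)$ is the sum of an element of $\LL^{U^c}(A)$ and an element of $\LL^{T^c}(A)$.
The span $\varphi$ carries the first into $\LL^{S'^c}(A')$ by the choice of $U$, and the second by Assumption \ref{ideal}.
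This proves the claim.

Restriction along a map $A'\to A$ defines a morphism $(A,S)\to(A',S)$ of $\JJ$ for every $S$.
Together with \eqref{split}, the claim therefore gives isomorphisms
\[
	M(A)\iso\lim_SG(A,S)\simeq\prod_{K\in T}\Gp\bigl(\Map(A,\Free(\BAut(K)))\bigr),
\]
natural in $A\in\PP_m^\op$.
They identify $M(A)\to M(\pt)^A$ with $\prod_K\sigma_{A,\BAut(K)}$.
As $\Map(K,K)$ is $p$-finite, Corollary \ref{segal-aut} applies to $\BAut(K)$, and the Segal condition follows.
\end{proof}

Let $B\in\PP_m$ be connected.
The span $\pt\leftarrow B\to\pt$ acts on $\LL(\pt)$ by
\begin{equation}\label{mult}
	Y\longmapsto\tau_{\leq r}B\times Y.
\end{equation}
Whenever this span is a morphism $(\pt,S)\to(\pt,S')$ of $\JJ$, the projections from $M(\pt)$ intertwine $|B|$ with the induced map $G(\pt,S)\to G(\pt,S')$.
This lets us compute cardinalities.

\subsection*{Failure of the bootstrap}

Let $1\leq m<\infty$, and take $r=m$ and $T=\TT_{m-1}$.
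Assumption \ref{ideal} holds by Lemma \ref{proper}(2).
We denote the resulting object by $N_m\in\Zm{m}$; its underlying spectrum is $R_m$.

\begin{lem}\label{Nm}
The cardinality $|\BB^mC_p|$ acts by zero on $\pi_*N_m(\pt)$, and the diagonal $N_m\to N_m^{\BB^{m+1}C_p}$ is an isomorphism.
\end{lem}

\begin{proof}
By \eqref{mult}, the span with apex $\BB^mC_p$ carries all of $\LL(\pt)$ into $\LL^{T^c}(\pt)$.
It is thus a morphism $(\pt,\varnothing)\to(\pt,S)$ for every $S$.
Since $G(\pt,\varnothing)=0$ and $\pi_*N_m(\pt)=\lim_S\pi_*G(\pt,S)$, the first claim follows.

Put $A=\BB^{m+1}C_p$, which is $m$-connected and in particular simply connected.
For $K\in\TT_{m-1}$, the space $X=\BAut(K)$ is $m$-truncated, so $\Gamma_AX=\Map(A,X)\simeq X$.
By Corollary \ref{segal-aut}, the diagonal $\Sph_p[X]\to\Sph_p[X]^A$ is an isomorphism.
Taking the product over $K$ gives the second claim on underlying spectra, which suffices.
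\end{proof}

\begin{thm}\label{universal-fails}
For $1\leq m<\infty$, the norm map of the constant $\BB^{m+1}C_p$-shaped diagram on $N_m$ is not an isomorphism.
In particular, $\Zm{m}$ is not $(m{+}1)$-semiadditive.
\end{thm}

\begin{proof}
Consider the composite in Lemma \ref{entry} for $Y=N_m$.
Its first map is a split monomorphism, and its last map is an isomorphism by Lemma \ref{Nm}.
If the norm were invertible, $|\BB^mC_p|$ would be a split monomorphism.
But it acts by zero on $\pi_0N_m(\pt)=\prod_K\ZZ_p\neq0$.
\end{proof}

\subsection*{Connective objects of every height}

Let $1\leq n\leq\infty$, and take $m=\infty$, $r=n-1$ and $T=\TT_r$.
Assumption \ref{ideal} is vacuous.
We denote the resulting object by $M_n\in\Zm{\infty}$; its underlying spectrum is $R_n$.
The object $M_1$ is Yuan's sphere.

\begin{thm}\label{heights}
For every $1\leq n\leq\infty$, the object $M_n$ has height $n$.
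More precisely, the limit of $\cdots\to M_n\to M_n$ along $|\BB^kC_p|$ vanishes for every $k<n$, and $|\BB^nC_p|$ is invertible on $M_n$ if $n<\infty$.
\end{thm}

\begin{proof}
Both statements can be checked on underlying spectra.
For $k=0$, the first holds because $R_n$ is $p$-complete.

Let $1\leq k<n$, and let $\beta$ be the span with apex $\BB^kC_p$.
By \eqref{mult} it sends a type $K$ to $\BB^kC_p\times K$, so it preserves $\LL^{S_j^c}(\pt)$ for every $j$.
It therefore defines an endomorphism of the tower $(\pt,S_j)_j$ in $\JJ$, which induces $|\BB^kC_p|$ on $M_n(\pt)\simeq\lim_jG(\pt,S_j)$.
The power $\beta^{j+1}$ carries all of $\LL(\pt)$ into $\LL^{S_j^c}(\pt)$, so its action on $G(\pt,S_j)$ factors through $G(\pt,\varnothing)=0$.
Exchanging the limit over $j$ with the limit along $\beta$ proves the first statement.

If $n<\infty$, then $\tau_{\leq r}\BB^nC_p\simeq\pt$, so the span with apex $\BB^nC_p$ acts on $\LL(\pt)$ as the identity.
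It then acts as the identity on each quotient $\pi_*G(\pt,S)$ of $\pi_*\Gp(\LL(\pt))$, and so on their limit $\pi_*M_n(\pt)$.
\end{proof}

The object $M_\infty$ also shows that cardinalities satisfy no universal linear relations.

\begin{cor}
The cardinalities $|K|$, for $K\in\TT_\infty$, are linearly independent over $\ZZ_{(p)}$ as natural endomorphisms of the identity of $\Zm{\infty}$.
\end{cor}

\begin{proof}
By \eqref{mult}, $|K|$ sends the basis vector of $\pi_0M_\infty(\pt)=\prod_{\TT_\infty}\ZZ_p$ indexed by $\pt$ to the one indexed by $K$.
\end{proof}

\section{Dualizable categories}

It remains to make the examples dualizable.
Almost modules \cite{GR} are a familiar source of dualizable categories that are not compactly generated (see \cite{Efimov}).
We use them to impose countably many relations, each up to an arbitrarily small shift of a filtration.
The objects of the previous section guarantee that the result is non-zero.

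\subsection*{Imposing relations}

Let $\EE$ be a compactly generated stable presentably symmetric monoidal category, whose compact objects are exactly its dualizable objects.
We write $\iHom$ for its internal hom.

\begin{prop}\label{hull}
Let $\XX$ be a countable set of objects of $\EE$, each a sequential colimit of compact objects.
Suppose that there is an object $N\in\EE$ such that
\begin{enumerate}
\item[(a)] there is a non-zero map $f\colon\one\to N$;
\item[(b)] $\iHom(X,N)=0$ for all $X\in\XX$;
\item[(c)] the functor $\pi_0\Map(-,N)$ takes sequential colimits to limits of abelian groups.
\end{enumerate}
Then there is a non-zero dualizable stable category $\DD$, with the structure of an $\EE$-module in $\PrL$, such that $X\otimes Y=0$ for all $X\in\XX$ and $Y\in\DD$.
\end{prop}

\begin{proof}
Let $\FF:=\Fun((\QQ,\leq),\EE)$ with the Day convolution.
For $W\in\EE$ and $a\in\QQ$, let $W\sh{a}\in\FF$ be the object that is constantly $W$ in degrees $\geq a$ and zero below.
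Thus $(\Lambda\otimes W\sh{a})_b\simeq\Lambda_{b-a}\otimes W$ for $\Lambda\in\FF$.
We identify $W$ with $W\sh{0}$.

Given $u\colon W\to\one$ in $\EE$ and a rational $\varepsilon>0$, let $J(u,\varepsilon)$ be the free associative algebra in $\FF$ on the pointed object $\one\to\cofib(W\sh{\varepsilon}\to\one)$.
The composite $W\sh{\varepsilon}\to\one\to J(u,\varepsilon)$ is null.
The James filtration of $J(u,\varepsilon)$ is exhaustive and natural in $u$.
It starts with $\one$, and its $s$-th quotient is $(\Sigma W)^{\otimes s}\sh{s\varepsilon}$.

\emph{Step 1: an algebra.}
Write each $X\in\XX$ as $\colim_kX_k$ with $X_k$ compact, and enumerate the pairs $(X,k)$ with $k\geq1$.
We construct algebras $\one=\Lambda^0\to\Lambda^1\to\cdots$ in $\FF$ such that
\begin{enumerate}
\item[(i)] $\Lambda^j_a$ is compact for all $a$, and zero for $a<0$;
\item[(ii)] the composite $\one\xrightarrow{f}N\to N\otimes\Lambda^j_1$, induced by the unit of $\Lambda^j$, is non-zero.
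\end{enumerate}
Suppose that $\Lambda^{j-1}$ is given, and let $(X,k)$ be the $j$-th pair.
For $l\geq k$, put $W_l:=X_k\otimes X_l^\vee$, and let $u_l\colon W_l\to\one$ be the mate of $X_k\to X_l$.
These maps form a tower over $\one$.
We shall take
\[
	\Lambda^j:=\Lambda^{j-1}\otimes J(u_l,1/k)
\]
for a suitable $l$.
For any $l$, the value of this object in degree $a$ has a finite filtration with quotients $\Lambda^{j-1}_{a-s/k}\otimes(\Sigma W_l)^{\otimes s}$ for $s\geq0$.
So (i) holds.

Let $C_l$ be its value in degree $1$.
For $s\geq1$ and compact $C$, condition (b) gives
\[
	\lim_l\bigl(N\otimes C\otimes W_l^{\otimes s}\bigr)\simeq C\otimes X_k^{\otimes s}\otimes\iHom(X^{\otimes s},N)=0.
\]
The filtration of $C_l$ is natural in $l$ and involves only $0\leq s\leq k$. Hence
\[
	N\otimes\Lambda^{j-1}_1\iso\lim_l(N\otimes C_l)\simeq\iHom(\colim_lC_l^\vee,N).
\]
By (c) we get
\[
	\pi_0\Map(\one,N\otimes\Lambda^{j-1}_1)\simeq\lim_l\pi_0\Map(\one,N\otimes C_l).
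\]
The image of $f$ on the left is non-zero, so it is non-zero in $N\otimes C_l$ for some $l$.
With this choice (ii) holds.

Put $\Lambda:=\colim_j\Lambda^j$.
Since $\one$ is compact, (ii) holds for $\Lambda$ as well.
In particular, the map $\Lambda_0\to\Lambda_1$ is non-zero.

\emph{Step 2: the category.}
Let $\mm:=\colim_k\one\sh{1/k}$.
The canonical map $\mm\to\one$ induces an isomorphism $\mm\otimes\mm\to\mm$.
Let $\DD\subset\LMod_\Lambda(\FF)$ be the full subcategory of modules $Y$ for which $\mm\otimes Y\to Y$ is an isomorphism.
It is presentable, and closed under colimits and under the action of $\EE$.
The functor $\mm\otimes-$ is a colimit preserving retraction onto $\DD$.
Since $\LMod_\Lambda(\FF)$ is compactly generated, $\DD$ is dualizable.
It contains $\mm\otimes\Lambda$, which is non-zero because $\Lambda_0\to\Lambda_1$ factors through $(\mm\otimes\Lambda)_1=\colim_k\Lambda_{1-1/k}$.

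\emph{Step 3: the relations.}
Let $X\in\XX$ and $k\geq1$.
By construction there is an $l\geq k$ such that $W_l\sh{1/k}\to\one\to\Lambda$ is null.
By duality, $X_k\sh{1/k}\to X_l\otimes\Lambda$ is null, and hence so is the induced map of free modules $X_k\sh{1/k}\otimes\Lambda\to X_l\otimes\Lambda$.
Shifting by $1/k$, we see that in the sequential colimit
\[
	X\otimes\mm\otimes\Lambda\simeq\colim_k\bigl(X_k\sh{2/k}\otimes\Lambda\bigr)
\]
the transition map from stage $k$ to stage $\max(l,2k)$ is null.
Thus $X\otimes\mm\otimes\Lambda=0$.
Every $Y\in\DD$ is a retract in $\FF$ of $\Lambda\otimes Y\simeq\mm\otimes\Lambda\otimes Y$, so $X\otimes Y=0$.
\end{proof}

\subsection*{The counterexamples}

We apply this to $\EE=\Fun(\Span(\PP_m),\Sp_{(p)})$.
Let $y(A)\in\EE$ corepresent evaluation at $A$.
These objects are compact generators, with $y(\pt)=\one$ and $y(A)\otimes y(B)\simeq y(A\times B)$.
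They are dualizable because every object of $\Span(\PP_m)$ is self-dual.
So the compact and dualizable objects of $\EE$ coincide.
For finite $k\leq m$, let $\beta_k$ be the endomorphism of $\one$ given by the span $\pt\leftarrow\BB^kC_p\to\pt$, and let $\one[\beta_k^{-1}]$ be its telescope.

\begin{lem}\label{apply}
Let $M\in\Zm{m}$ be as in Definition \ref{M}, with $T\neq\varnothing$.
Let $\XX$ be a countable set of sequential colimits of compact objects of $\EE$, such that $\iHom(X,M)=0$ for all $X\in\XX$.
Then there is a non-zero dualizable $m$-semiadditive $p$-local stable category $\DD$, which is an $\EE$-module annihilated by $\XX$, and in which $\beta_k$ acts as $|\BB^kC_p|$.
\end{lem}

\begin{proof}
We add to $\XX$ the countably many objects $X_A:=\cofib(\one[A]\to y(A))$ for $A\in\PP_m$.
The skeletal filtration of $A$ presents $X_A$ as a sequential colimit of compact objects.
For $M'\in\EE$, the value of $\iHom(X_A,M')$ at $B$ is the fiber of $M'(A\times B)\to M'(B)^A$.
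So these internal homs all vanish if and only if $M'\in\Zm{m}$.

Take $N:=M/p$.
It satisfies conditions (a) and (b) of Proposition \ref{hull}, by Proposition \ref{monoid} and the assumption on $\XX$.
For (c), let $I$ denote Brown--Comenetz duality, so that $\pi_0IE=\Hom(\pi_0E,\QQ/\ZZ)$.
Each $G(A,S)$ is the $p$-complete suspension spectrum of a $\pi$-finite space.
Hence the values of $G/p$ have finite homotopy groups, and $G/p\simeq I(I(G/p))$.
Since $I$ takes colimits to limits, $N\simeq I\circ\Phi$, where $\Phi$ is the left Kan extension of $I(G/p)$ along $\rho^\op$.
It follows that
\[
	\pi_0\Map(Y,N)\simeq\Hom\Bigl(\pi_0\int^AY(A)\otimes\Phi(A),\ \QQ/\ZZ\Bigr)
\]
naturally in $Y\in\EE$, which implies (c).

Let $\DD$ be the category given by Proposition \ref{hull}.
The localization $\Zm{m}$ is the quotient of $\EE$ by the localizing ideal generated by the $X_A$.
This ideal annihilates $\DD$, so $\DD$ is a $\Zm{m}$-module, and it is $m$-semiadditive by Proposition \ref{mode}.
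For $Y\in\DD$, the functor $-\otimes Y\colon\Zm{m}\to\DD$ preserves colimits and therefore cardinalities.
This gives the last claim.
\end{proof}

\begin{thm}\label{dbl-fails}
For every $1\leq m<\infty$ there is a non-zero dualizable $m$-semiadditive $p$-local stable category $\DD$ such that
\[
	\Nm\colon Y[\BB^{m+1}C_p]\too Y^{\BB^{m+1}C_p}
\]
is not an isomorphism for any non-zero $Y\in\DD$.
\end{thm}

\begin{proof}
Put $A=\BB^{m+1}C_p$.
Let $\XX$ consist of $\cofib(\one\to\one[A])$ and $\one[\beta_m^{-1}]$.
Their internal homs into $N_m$ are the fiber of $N_m^A\to N_m$ and the limit of $N_m$ along $|\BB^mC_p|$.
Both vanish by Lemma \ref{Nm}, so Lemma \ref{apply} provides a category $\DD$.

For every $Y\in\DD$ the map $Y\to Y[A]$ is an isomorphism.
Passing to right adjoints, so is $Y^A\to Y$.
If the norm map of $Y$ is an isomorphism, then $|\BB^mC_p|$ is invertible on $Y$ by Lemma \ref{entry}.
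In that case $Y\simeq\one[\beta_m^{-1}]\otimes Y=0$.
\end{proof}

\begin{thm}\label{dbl-heights}
For every $1\leq n\leq\infty$ there is a non-zero dualizable $\infty$-semiadditive $p$-local stable category $\DD$ all of whose objects have height $n$.
If $n<\infty$, it can be chosen so that $\Tn\otimes Y=0$ for all $Y\in\DD$, and in particular so that it is not a module over $\Sp_{\Tn}$.
\end{thm}

\begin{proof}
We apply Lemma \ref{apply} to $M_n$.
Let $\XX$ consist of the telescopes $\one[\beta_k^{-1}]$ for $0\leq k<n$, together with $\cofib(\beta_n)$ and $\Tn\otimes\one$ if $n<\infty$.
The internal homs into $M_n$ from all but the last of these vanish by Theorem \ref{heights}.
The last one is an object of $\Zm{\infty}$ with underlying spectrum $\hom(\Tn,R_n)$.
This vanishes because $\Tn$ is $\Fp$-acyclic, while $R_n$ is connective and $p$-complete, hence $\Fp$-local.

In the resulting category $\DD$, an object of height $\leq k$ for some $k<n$ is zero, so every object has height $>k$ for all $k<n$.
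If $n<\infty$, then $|\BB^nC_p|$ is invertible and $\Tn$ acts by zero.
The localization of $\Tn$ generates $\Sp_{\Tn}$, so it cannot annihilate a non-zero $\Sp_{\Tn}$-module.
\end{proof}

\end{document}
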